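\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cm}{C^m_{\infty\omega}}

\begin{document}

\title[Choiceless Polynomial Time on bounded colour classes]
{Choiceless Polynomial Time on bounded colour classes via Sylow subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} \noindent
We determine the colour groups for which Choiceless Polynomial Time captures
polynomial time on relational structures with bounded colour classes. They are
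the groups whose Sylow subgroups are all abelian. In particular, it captures
polynomial time on structures with colour classes of size at most $q$ if and
only if $q\le3$.
\end{abstract}

\maketitle

\section{Introduction}

Choiceless Polynomial Time with counting (CPT) was introduced in
\cite{BGS1, BGS2} as a candidate for a logic capturing polynomial time. It has
recently been shown to fall short on the class of all finite structures
\cite{OAI}, even after adding rank operators and witnessed symmetric choice
\cite{Lean}. Its standard test case has long been the structures with bounded
colour classes, which include the examples of \cite{CFI}. Their isomorphism
problem is in polynomial time \cite{FHL}, but the algorithm depends on choosing
generators of permutation groups.

Abu Zaid, Gr\"adel, Grohe and Pakusa \cite{AGGP} proved that CPT captures
polynomial time on these structures when the automorphism group of each colour
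class is abelian. This covers classes of size two. Lichter and Schweitzer
\cite{LS} treated dihedral groups for graphs, and dihedral groups of odd degree
for ternary structures. These results leave open which groups are within reach
of CPT, and up to what size of colour class. This paper answers both questions
for relational structures of unrestricted arity.

A finite relational structure is \emph{$q$-bounded} if one of its relations is
a total preorder whose equivalence classes, the \emph{colour classes}, have at
most $q$ elements. The \emph{colour group} of a class is the automorphism group
of the substructure induced on it. We say that CPT \emph{captures polynomial
time} on a class of structures if, for each finite vocabulary, every
isomorphism-invariant polynomial time property agrees on the class with a
property defined by a CPT program.
\medskip

\noindent{\bf Theorem} {\it
{\rm(i)} For every $q$, CPT captures polynomial time on the $q$-bounded
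structures whose colour groups have only abelian Sylow subgroups.

{\rm(ii)} If $\Gamma\le\Sym(q)$ has a non-abelian Sylow subgroup, then CPT does
not capture polynomial time on the $q$-bounded structures all of whose colour
groups are permutation isomorphic to $\Gamma$.}
\medskip

The Sylow subgroups of $\Sym(3)$ are abelian, while $\Sym(4)$ contains the
dihedral group of order $8$. This gives the exact bound.
\medskip

\noindent{\bf Corollary} {\it CPT captures polynomial time on $q$-bounded
structures if and only if $q\le3$.}
\medskip

Solubility plays no role: the alternating group $A_5$ falls under (i), and every
non-abelian $p$-group under (ii). The dihedral group of order $2l$ falls under
(i) exactly when $4\nmid l$. Thus the result of \cite{LS} for odd dihedral
groups extends to all arities, whereas their result for graphs does not.

For (i) we reduce canonisation, as in \cite{AGGP}, to deciding whether a system
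of cosets has a solution. To each local solution we attach an obstruction to
extending it, which is a diagram of torsors under abelian groups. It can be
evaluated in CPT by \cite{AGGP}. We prove that when the Sylow subgroups are
abelian there is no other obstruction. Tests which fix a local solution and then
solve a linear system are familiar in constraint satisfaction
\cite{OC, Zhuk, BHZ}, and stronger ones than ours are now known to handle all
finite groups \cite{Univ}. By (ii), no test which does so can be run in CPT.

For (ii) we use the method of supports \cite{BGS1, DRR}. The idea of forcing
small supports by making the flows on a three-dimensional grid central in a
non-abelian group of symmetries is, as far as we know, due to \cite{OAI}. We
claim no novelty for that idea, nor for the bare failure of CPT at some large
size of colour class. What (ii) requires is a construction in which each colour
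class carries only one commutator, for an arbitrary prime and an arbitrary
non-abelian $p$-group. We give the proof in full and use no result of
\cite{OAI}.
\medskip

{\bf Notation.}
All groups and structures are finite. An \emph{A-group} is a group whose Sylow
subgroups are all abelian; subgroups, quotients and products of A-groups are
A-groups. A \emph{torsor} under $G$ is a set with a simply transitive left action
of $G$, and a \emph{coset} in it is an orbit of a subgroup. For a normal subgroup
$N$ and a torsor $T$ we write $T/N$ for the set of $N$-orbits, a torsor under
$G/N$.

In Section \ref{sect:ab} we use the usual description of CPT by computations
with hereditarily finite sets. Such a computation can iterate polynomially
often, run a program on each member of a definable family of structures, and
simulate any polynomial time algorithm on an ordered structure \cite{BGS1, BGS2}.
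In Section \ref{sect:twist} we use an equivalent description by interpretations,
which is recalled there.

\section{Abelian obstructions}\label{sect:ab}

\subsection{Coset systems}
Fix $q$ and $r\ge2$. Let $\fA$ be a $q$-bounded structure with colour classes
$C_1,\dots,C_\ell$, in order, whose colour groups are A-groups. Let $L_i$ be the
set of bijections $C_i\to\{1,\dots,|C_i|\}$ which take the structure induced on
$C_i$ to its lexicographically least copy. It is a torsor under the automorphism
group $G_i$ of that copy, which is isomorphic to the colour group. For
$U\subset\{1,\dots,\ell\}$ put
$$
L_U:=\prod_{i\in U}L_i,\qquad G_U:=\prod_{i\in U}G_i.
$$
For $U$ of bounded size both can be constructed in CPT. The elements of $G_U$ are
tuples of permutations of numbers, so they are canonically ordered, unlike those
of $L_U$.

\begin{definition}
A \emph{coset system} of arity $r$ is a family of subsets $X_U\subset L_U$, for
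$|U|\le r$, each of which is empty or a coset. A \emph{solution} is an element
of $\prod_iL_i$ whose restriction to each such $U$ lies in $X_U$.
\end{definition}

We extend a system of arity $r$ to arity $3r$ by setting $X_U=L_U$ for
$r<|U|\le3r$. A system of arity $3r$ is \emph{consistent} if all $X_V$ are
non-empty and restriction maps $X_V$ onto $X_U$ whenever $U\subset V$. Then $X_V$
is a torsor under $H_V:=\{g\in G_V:gX_V=X_V\}$, and the projections $H_V\to H_U$
are surjective.

\subsection{The obstruction}
Take a consistent system and fix $U$ with $|U|\le r$. For $V\supset U$ with
$|V|\le3r$ set
$$
N_V:=\ker(H_V\to H_U),\qquad Q_V:=X_V/[N_V,N_V].
$$
Restriction induces maps $Q_{V'}\to Q_V$ for $V\subset V'$, and $Q_U=X_U$. The
fibres of $Q_V\to X_U$ are torsors under the abelian group $N_V/[N_V,N_V]$.

\begin{definition}
An element $a\in X_U$ is \emph{unobstructed} if it is the image of an element of
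$\varprojlim_VQ_V$. A consistent system is \emph{stable} if every element of
every $X_U$, $|U|\le r$, is unobstructed.
\end{definition}

The restriction of a solution is unobstructed. Moreover $\varprojlim Q_V$ is
either empty or a torsor under $\varprojlim H_V/[N_V,N_V]$. So the set of
unobstructed elements of $X_U$ is empty or a coset.

\begin{lem}\label{lem:alg}
There is a CPT procedure which, given a coset system of arity $r$, either
correctly reports that it has no solution, or produces a stable system with the
same solutions.
\end{lem}

\begin{proof}
For $U\subset V$, delete from $X_V$ the elements whose restriction is not in
$X_U$, and from $X_U$ those which do not extend to $X_V$. Repeat until nothing
changes. If some set is empty, report failure. Otherwise the system is
consistent; delete all obstructed elements and start again, stopping when there
are none. These steps keep each set empty or a coset, and they preserve the
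solutions. There are polynomially many elements to delete.

It remains to decide in CPT whether $a\in X_U$ is obstructed. Form a structure
whose colour classes are the fibres of the $Q_V$ over $a$, ordered
lexicographically by $V$. They have size at most $q':=(q!)^{3r}$. Give it one
binary relation for the maps between distinct fibres, and binary relations
$E_1,\dots,E_{q'}$, where $E_l$ is, on the fibre of $Q_V$, the graph of the
$l$th element of $N_V$ (if there is one). An automorphism of a colour class
commutes with a transitive abelian group, so it belongs to that group. Hence this
structure is $q'$-bounded with abelian colour groups.

The element $a$ is unobstructed if and only if one can pick a point in each
colour class compatibly with the maps. This property is invariant under
isomorphism. It is decidable in polynomial time, since after choosing base
points it is a system of linear equations over finite abelian groups. By the
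main theorem of \cite{AGGP}, CPT captures polynomial time on $q'$-bounded
structures with abelian colour groups. So the test can be run in CPT, for all $U$
and $a$ in parallel.
\end{proof}

\subsection{Chief factors}
The hypothesis on Sylow subgroups enters only through the following Lemma. It is
part of the classical theory of A-groups (compare \cite{Ol}); we include the
short proof.

\begin{lem}\label{lem:A}
Let $G$ be an A-group with a unique minimal normal subgroup $M$. Suppose that $M$
is abelian, and let $C$ be its centraliser. Then $C$ is abelian, and every chief
factor of $G$ inside $C$ has centraliser $C$.
\end{lem}

\begin{proof}
In an A-group the centre meets the derived subgroup trivially, by transfer to the
Sylow subgroups \cite{Taunt}. Since $M$ is central in $C$, the normal subgroup
$[C,C]$ of $G$ does not contain $M$. So it is trivial. The Sylow subgroups of $C$
are now normal in $G$, so $C$ is a $p$-group for some $p$. Any Sylow
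$p$-subgroup of $G$ is abelian and contains $M$, so it lies in $C$. Thus $G/C$
has order prime to $p$.

Let $D\supset C$ be the centraliser of a chief factor inside $C$. Since $D/C$ has
order prime to $p$ and acts trivially on a non-trivial subquotient of $C$, its
group of fixed points in $C$ is non-trivial. This group is normal in $G$, so it
contains $M$. Hence $D\subset C$.
\end{proof}

Fix a consistent system. A \emph{quotient} is a pair $\xi=(U,N)$ with $|U|\le r$
and $N$ normal in $H_U$. It has a group $G_\xi:=H_U/N$ and a torsor
$T_\xi:=X_U/N$. For another quotient $\eta=(W,N')$, write $\eta\le\xi$ if the
surjection $X_{U\cup W}\to T_\eta$ factors through $X_{U\cup W}\to T_\xi$. We then
get compatible surjections $T_\xi\to T_\eta$ and $G_\xi\to G_\eta$.

By consistency, $U\cup W$ can be replaced here by any larger set of size at most
$3r$. Therefore $\le$ is transitive and the surjections compose. We identify
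$\xi$ and $\eta$ when $\xi\le\eta\le\xi$. The quotients below $\xi$ then
correspond bijectively to the normal subgroups $N$ of $G_\xi$, and we denote them
by $\xi/N$.

\begin{definition}
The \emph{type} of a chief factor of $G_\xi$ with centraliser $C$ is the pair
$(\xi/C,\epsilon)$, where $\epsilon$ records whether the factor is abelian. A
quotient $\eta$ is \emph{irreducible} if $G_\eta$ has a unique minimal normal
subgroup $M_\eta$. Its type is then the type of $M_\eta$.
\end{definition}

Chief factors which are $G_\xi$-isomorphic have the same type, and the type does
not change on pulling back to a larger quotient. Order all pairs
$(\gamma,\epsilon)$ linearly, in such a way that $|G_\gamma|$ is non-decreasing
and, for each $\gamma$, the non-abelian type precedes the abelian one.

Let $\eta$ be irreducible of type $\tau=(\gamma,\epsilon)$. If $M_\eta$ is
abelian, set $\beta:=\gamma$. Otherwise $M_\eta$ has trivial centraliser, so
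$\eta=\gamma$, and we set $\beta:=\eta/M_\eta$. In both cases $\beta\le\eta$
depends only on $\tau$. We call it the \emph{base} of $\tau$.

\begin{lem}\label{lem:types}
The chief factors of $G_\eta$ inside $\ker(G_\eta\to G_\beta)$ have type $\tau$.
The chief factors of $G_\beta$ have type $<\tau$.
\end{lem}

\begin{proof}
In the abelian case the first claim is Lemma \ref{lem:A}. A chief factor of
$G_\beta=G_\gamma$ has type $(\gamma',\epsilon')$ with $\gamma'\le\gamma$. If
$\gamma'=\gamma$ then its centraliser is trivial, so it is non-abelian. Either
way its type precedes $\tau$.

In the non-abelian case the kernel is $M_\eta$, and $M_\eta$ centralises every
chief factor above it.
\end{proof}

\subsection{There is no further obstruction}

\begin{thm}\label{thm:stable}
Every stable system has an element of $\prod_iL_i$ whose restriction to $U$ lies
in $X_U$ for all $|U|\le r$.
\end{thm}

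\begin{proof}
We choose elements $t_\eta\in T_\eta$ for the irreducible quotients $\eta$, one
type at a time, maintaining the following condition.
\begin{itemize}
\item[$(*)$] For every quotient $\xi$, some element of $T_\xi$ maps to $t_\eta$
for all the irreducible $\eta\le\xi$ treated so far.
\end{itemize}
In any finite group the kernels of the irreducible quotients intersect trivially.
So the element in $(*)$ is unique once all irreducible $\eta\le\xi$ have been
treated. At the end we therefore obtain elements $t_\xi$, for all $\xi$, which
are compatible with the maps $T_\xi\to T_\eta$. Those for $\xi=(U,1)$ prove the
Theorem.

Suppose that the types $<\tau$ have been treated and that some irreducible
quotient has type $\tau$. Let $\beta$ be the base of $\tau$. By Lemma
\ref{lem:types} all irreducible quotients of $\beta$ have been treated, so $(*)$
determines a unique $t_\beta\in T_\beta$. Call $\xi$ \emph{relevant} if it has an
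irreducible quotient of type $\tau$. We first choose the $t_\eta$ of type $\tau$
so that
\begin{itemize}
\item[$(**)$] for every relevant $\xi$, some $t'\in T_\xi$ maps to $t_\beta$ and
to $t_\eta$ for all irreducible $\eta\le\xi$ of type $\tau$.
\end{itemize}

If $\tau$ is non-abelian there is only one $\eta$ of this type, and any lift of
$t_\beta$ will do.

If $\tau$ is abelian, write $\beta=(U,N)$ and lift $t_\beta$ to $a\in X_U$. By
stability there is a compatible family $x_V\in Q_V$ over $a$. Let $\eta=(W,N')$
be irreducible of type $\tau$, and put $V=U\cup W$. The image of $N_V$ in
$G_\eta$ lies in $\ker(G_\eta\to G_\beta)$, which is abelian by Lemma
\ref{lem:A}. So $X_V\to T_\eta$ factors through $Q_V$, and we let $t_\eta$ be the
image of $x_V$. If $\eta$ is also represented on $W'$, comparison with
$x_{U\cup W\cup W'}$ shows that we get the same element. If a relevant $\xi$ is
represented on $W$, so are all its quotients. Lifting $x_{U\cup W}$ to
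$X_{U\cup W}$ and projecting to $T_\xi$ gives $(**)$.

It remains to restore $(*)$ for a relevant $\xi$. In $G_\xi$, let $B$ be the
kernel of the map to $G_\beta$. Let $D$ be the intersection of the kernels of the
irreducible quotients of type $<\tau$, and $E$ the same for type $\tau$. Both lie
in $B$. By Lemma \ref{lem:types} and the Jordan--H\"older theorem, the chief
factors above $D$ have type $<\tau$, while those between $E$ and $B$ have type
$\tau$. So there is no chief factor between $ED$ and $B$, that is,
$$
ED=B.
$$
Let $t\in T_\xi$ be given by $(*)$ for the types $<\tau$, and $t'$ by $(**)$.
Both map to $t_\beta$, so $t'=ed\,t$ with $e\in E$ and $d\in D$. The element
$d\,t=e^{-1}t'$ has all the required images.
\end{proof}

With Lemma \ref{lem:alg} this gives

\begin{cor}\label{cor:solve}
If the colour groups are A-groups, then CPT decides whether a coset system of
arity $r$ has a solution. $\hfill\square$
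\end{cor}

\subsection{Canonisation}
We now prove part (i) of the Theorem, following the scheme of \cite{AGGP}. Let
$r$ bound the arities of the vocabulary. An element of $L_U$ carries the
substructure induced on $\bigcup_{i\in U}C_i$ to a structure on the ordered set
$\{(i,l):i\in U,\ 1\le l\le|C_i|\}$. Partition $L_U$ according to this image.
Each block is a coset, under the stabiliser of the image in $G_U$, and the blocks
are ordered lexicographically by their images.

Start with $X_U=L_U$ for all $|U|\le r$, and run through these sets $U$ in
lexicographic order. At $U$, replace $X_U$ by the first block for which the
system still has a solution. Such a block exists, and Corollary \ref{cor:solve}
finds it. At the end the system has a solution, and every solution carries $\fA$
to the union of the chosen images. So we have constructed in CPT an ordered
structure isomorphic to $\fA$, on which any polynomial time algorithm can be
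simulated. $\hfill\square$

\section{Commutators and supports}\label{sect:supp}

From now on $\Gamma\le\Sym(q)$ has a non-abelian Sylow $p$-subgroup. In that
subgroup pick $a$ in the second centre but not in the centre, and $b$ not
commuting with $a$. Replacing $a$ by a power, we may assume that
$$
c:=[a,b]\ \text{ has order $p$ and is central in }\ P:=\langle a,b\rangle.
$$

\subsection{Cochains on a box}
Consider the cubical complex $[0,n]^3$, with edges $E$ and square faces $F$.
Orient them, and write $[f:e]\in\{0,\pm1\}$ for the incidence numbers. Chains and
cochains have coefficients in $\FF_p$. A \emph{plane} is a subcomplex
$\{x_l=i\}$, with $l\in\{1,2,3\}$ and $i\in\{0,\dots,n\}$.

\begin{lem}\label{lem:fill}
Let $\phi$ be a $1$-cochain such that $\delta\phi$ is non-zero on at most $w\le n$
faces. Then $\phi$ differs by a coboundary from a cochain which is non-zero on at
most $9w^3$ edges.
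\end{lem}

\begin{proof}
Call a face \emph{bad} if $\delta\phi$ is non-zero on it, and a plane \emph{bad}
if it contains a bad face. At most $w$ planes are bad, so there is a good plane in
each of the three directions. List the good planes, starting with one in each
direction. Each plane after the first meets the union of its predecessors in a
non-empty connected graph, and $\phi$ is a coboundary on each. So $\phi$ is a
coboundary on their union, and we may assume that it vanishes there.

Suppose that $\phi(e)\ne0$, where $e$ joins $(i,j,k)$ to $(i+1,j,k)$. Then the
planes $x_2=j$ and $x_3=k$ are bad. Consider the strip of faces in the plane
$x_3=k$ joining $e$ to a parallel edge in a good plane $x_2=j'$. Its two sides lie
in the planes $x_1=i$ and $x_1=i+1$. Summing $\delta\phi$ over the strip shows
that one of these two planes is bad, or else the strip contains a bad face. This
leaves at most $3w$ values of $i$, and so at most $3w^3$ edges $e$. The other two
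directions are the same.
\end{proof}

\subsection{The group}
Let $\Pi$ be the set of incident pairs $(e,f)\in E\times F$, and put
$M:=\FF_p^{E\sqcup\Pi}$. We say that the coordinates $e$ and $(e,f)$ lie
\emph{over} the edge $e$. For $u\in M$ and $S\subset E$, write $u|_S$ for the
restriction of $u$ to the coordinates over $S$. Define a $1$-chain $y(u)$ and a
$0$-chain $\dv u$ by
$$
y(u)_e:=u_e-\sum_f[f:e]\,u_{ef},\qquad \dv u:=\partial y(u),
$$
and set
$$
K:=\{k\in M:\dv k=0\},\qquad K_S:=\{k\in K:k|_S=0\}.
$$
If $Z_1$ denotes the space of $1$-cycles, then $k\mapsto(y(k),(k_{ef}))$
identifies $K$ with $Z_1\oplus\FF_p^\Pi$.

We realise $K$ as the derived subgroup of a subgroup of a power of $P$. Let
$F'=\{f':f\in F\}$ be a copy of $F$, let $I:=E\sqcup F'\sqcup F$, and let
$\hat I=\{\hat x:x\in I\}$ be a copy of $I$. Put $J:=E\sqcup\Pi\sqcup\hat I$.
Identify $u\in M$ with the central element of $P^J$ whose coordinates are
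$c^{u_j}$ for $j\in E\sqcup\Pi$ and $1$ on $\hat I$. For $i\in\ZZ^I$ define
$h(i)\in P^J$ by
\begin{equation}\label{eq:h}
\begin{aligned}
h(i)_e&=a^{i_e}\,b^{\sum_f[f:e]\,i_f},&
h(i)_{ef}&=a^{i_e-i_{f'}}\,b^{i_f},\\
h(i)_{\hat x}&=a^{i_x}\quad(x\in E\sqcup F'),\qquad&
h(i)_{\hat f}&=b^{i_f}\quad(f\in F).
\end{aligned}
\end{equation}
Let $h_x$, for $x\in I$, be the values of $h$ on the basis vectors, and let
$H\le P^J$ be the group that they generate.

Using $[a^k,b^l]=c^{kl}$, one finds that the only non-trivial commutators of
generators are, up to inversion,
\begin{equation}\label{eq:comm}
[h_e,h_f]=(0,\,1_{ef})\ \text{ for }(e,f)\in\Pi,\qquad
[h_{f'},h_f]=\Big(\partial f,\,-\sum_{e\subset f}1_{ef}\Big),
\end{equation}
written in $Z_1\oplus\FF_p^\Pi$. Since every $1$-cycle in the box is a boundary,
these span $K$. Therefore $[H,H]=K$ is central, and
$H=\{h(i)k:i\in\ZZ^I,\ k\in K\}$.

\begin{remark}
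The coordinates in $\Pi$ are what allow us to stay inside $P$. Without them each
of the faces around an edge would contribute an independent commutator to it, and
the edge would need a larger group. The coordinates in $\hat I$ record the
exponents. They are needed because $c$ may be a power of $a$, as in the
quaternion group.
\end{remark}

\subsection{Small supports}

\begin{thm}\label{thm:supp}
Let $t$ be an integer with $1\le t\le n/10$. Every subgroup $H_0\le H$ of index at
most $p^t$ contains $K_S$ for some $S\subset E$ with $|S|\le10^4t^4$.
\end{thm}

\begin{proof}
The map $i\mapsto h(i)K$ is a surjective homomorphism $\ZZ^I\to H/K$, and the
commutator induces an alternating bilinear map
$\omega\colon\FF_p^I\times\FF_p^I\to K$. The preimage of $H_0K/K$ has index at
most $p^t$ in $\ZZ^I$. So its reduction $W\subset\FF_p^I$ has codimension at most
$t$, and $\omega(W,W)\subset H_0\cap K$.

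Let $\chi\colon K\to\FF_p$ be a linear form vanishing on $H_0\cap K$. Then
$\chi\circ\omega$ vanishes on $W\times W$, so its matrix has rank at most $2t$.
By \eqref{eq:comm} each row has at most five non-zero entries. Since at most $2t$
rows span all the rows, there are at most $10t$ non-zero columns.

Write $\chi=(\phi,\psi)$ on $Z_1\oplus\FF_p^\Pi$, where $\phi$ is a $1$-cochain.
By \eqref{eq:comm} the entries of the matrix at $(e,f)$ and $(f',f)$ are
$$
\psi_{ef}\qquad\text{and}\qquad\delta\phi(f)-\sum_{e\subset f}\psi_{ef}.
$$
If $\psi_{ef}\ne0$ then the column of $e$ is non-zero. If $\delta\phi(f)\ne0$
then the column of $f$ is non-zero. So $\psi$ lives over at most $10t$ edges, and
by Lemma \ref{lem:fill} we can take $\phi$ to live on at most $9000t^3$ edges
without changing $\chi$. Hence $\chi$ vanishes on $K_{S_\chi}$ for a set $S_\chi$
of at most $10^4t^3$ edges.

Finally $H_0\cap K$ has codimension at most $t$ in $K$, so it is the common kernel
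of at most $t$ such forms. Take $S$ to be the union of their sets $S_\chi$.
\end{proof}

\subsection{The structures}\label{sec:struct}
For a vertex $v$, let $J_v\subset J$ consist of the coordinates over the edges at
$v$, together with those $\hat x$ for which $i_x$ occurs in the formulae
\eqref{eq:h} for these coordinates. There are at most $6$ edges and $12$ faces at
$v$, so $|J_v|\le60$. For $\lambda\in\FF_p$ let $R_v^\lambda\subset P^{J_v}$ be
the projection of
$$
\{hu:h\in H,\ u\in M,\ (\dv u)_v=\lambda\}.
$$
It is invariant under left multiplication by $H$, and multiplication by $u\in M$
takes it to $R_v^{\lambda+(\dv u)_v}$.

Given a $0$-chain $z$, we define a structure $\fA_n(z)$ with universe
$J\times\{1,\dots,q\}$. Its preorder comes from a fixed lexicographic order on
$J$. For $j\in J$ and $g\in\Sym(q)$ put
$\langle j,g\rangle:=\big((j,g(1)),\dots,(j,g(q))\big)$. There are two further
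relations:
\begin{itemize}
\item one of arity $q$, consisting of the $\langle j,g\rangle$ with $j\in J$ and
$g\in\Gamma$;
\item one of arity $60q$, consisting of the concatenations of the
$\langle j,g_j\rangle$, $j\in J_v$, for all vertices $v$ and all
$g\in R_v^{z_v}$. We concatenate in the order of $J$, and pad short tuples by
repeating their last entry.
\end{itemize}
The vertex $v$ can be read off from the colours of a tuple in the second
relation. Every colour group is $\Gamma$, and $H$ acts on $\fA_n(z)$ by
automorphisms. Each $u\in M$ defines an isomorphism
\begin{equation}\label{eq:shift}
u\colon\fA_n(z)\longrightarrow\fA_n(z+\dv u).
\end{equation}
Fix a vertex $o$, and write $1_o$ for the corresponding $0$-chain.

\begin{lem}\label{lem:noniso}
The structures $\fA_n(0)$ and $\fA_n(1_o)$ are not isomorphic.
\end{lem}

\begin{proof}
An isomorphism $\fA_n(0)\to\fA_n(z)$ preserves each colour class, so it is an
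element $g\in\Gamma^J$. As $1\in R_v^0$, the restriction of $g$ to $J_v$ lies in
$R_v^{z_v}$. So it agrees on $J_v$ with $h(i)u$, for some $i$ and $u$ depending on
$v$ with $(\dv u)_v=z_v$. For $j\in J_v\setminus\hat I$, the coordinates
$g_{\hat x}$ determine $h(i)_j$ by \eqref{eq:h}, and then $g_j$ determines $u_j$.
Thus $u_j$ does not depend on $v$. We obtain a single $u\in M$ with $\dv u=z$.
The coefficients of a boundary sum to zero, so $z\ne1_o$.
\end{proof}

\section{Twists}\label{sect:twist}

\subsection{Setup}
Let $T\subset E$ with $|T|\le n$. Call a vertex \emph{$T$-free} if none of the
three planes through it contains an edge of $T$. Such vertices exist, because an
edge lies in at most one plane in each direction. Any two of them are joined by a
path avoiding $T$, because planes in different directions meet. Define
$$
\mathcal U_T:=\{u|_T:u\in M,\ \dv u=1_o-1_v\text{ for some $T$-free vertex }v\}.
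$$
Moving $v$ along a path which avoids $T$ does not change $u|_T$. Therefore
$\mathcal U_T$ is a single coset of $K|_T$. It follows that, for $T\subset T'$
with $|T'|\le n$,
\begin{equation}\label{eq:ext}
\mathcal U_{T'}\to\mathcal U_T\ \text{ is surjective, and its fibres are cosets
of }K_T|_{T'}.
\end{equation}

Fix an integer $s\ge1$. Let $\fA$ be a structure on which $K$ acts by
automorphisms. A \emph{support} of an element $x$ is a set $S\subset E$ with
$|S|\le s$ such that $K_S$ fixes $x$. We call $\fA$ \emph{supported} if each
element has a support. Let $\fA[T]$ be the substructure induced on the elements
which have a support inside $T$. Since $K$ is abelian, it preserves $\fA[T]$.

\begin{definition}
A \emph{twist} between supported structures $\fA$ and $\fB$ is a family of
isomorphisms
$$
\theta_u\colon\fA[T]\longrightarrow\fB[T],\qquad |T|\le n,\ u\in\mathcal U_T,
$$
which is compatible with restriction to subsets of $T$ and satisfies
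\begin{equation}\label{eq:equiv}
\theta_{u+k|_T}=\theta_u\circ k=k\circ\theta_u\qquad(k\in K).
\end{equation}
\end{definition}

\begin{lem}\label{lem:start}
There is a twist between $\fA_n(0)$ and $\fA_n(1_o)$.
\end{lem}

\begin{proof}
A point $(j,l)$ is fixed by $M$ unless $j$ lies over an edge $e$ and $c$ moves
$l$. In that case $\{e\}$ is a support. Moreover every support contains $e$,
because for a suitable $f$ the element $[h_e,h_f]\in K$ moves the point and lives
over $e$ alone. So $\fA_n(z)[T]$ consists of the colour classes over $T$ and the
points fixed by $M$. In particular the action of $u\in M$ on it depends only on
$u|_T$.

Suppose that $\dv u=1_o-1_v$, with $v$ a $T$-free vertex. By \eqref{eq:shift}, $u$
gives an isomorphism $\fA_n(0)[T]\to\fA_n(1_o-1_v)[T]$. No edge at $v$ lies in
$T$, and a tuple belonging to $v$ lists whole colour classes over these edges. So
no such tuple lies in the substructure, and
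$\fA_n(1_o-1_v)[T]=\fA_n(1_o)[T]$. These isomorphisms are compatible with
restriction and satisfy \eqref{eq:equiv}.
\end{proof}

\subsection{Counting logic}
Let $\Cm$ be infinitary logic with $m$ variables and the quantifiers
$\exists^{\ge l}$. The next Lemma is an instance of the bijective game of
\cite{Hella}.

\begin{lem}\label{lem:count}
Let $\theta$ be a twist between $\fA$ and $\fB$, and suppose that $(m+2)s\le n$.
For every formula $\varphi$ of $\Cm$, every $u\in\mathcal U_T$ and every tuple
$\bar x$ in $\fA[T]$,
$$
\fA\models\varphi(\bar x)\iff\fB\models\varphi(\theta_u\bar x).
$$
\end{lem}

\begin{proof}
We use induction on $\varphi$. Only the quantifiers need an argument. Shrinking
$T$, we may assume that $|T|\le ms$.

Given an element $x$ of $\fA$, choose a support $S$ and an extension
$u'\in\mathcal U_{T\cup S}$ of $u$. By \eqref{eq:equiv}, $\theta_{u'}$ maps the
orbit $K_Tx$ bijectively onto a $K_T$-orbit of $\fB$. This orbit does not depend
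on $u'$, by \eqref{eq:ext} and \eqref{eq:equiv}. Nor does it depend on $S$, as one
sees by extending $u$ to $T\cup S\cup S'$ for a second support $S'$. So we have a
map from the $K_T$-orbits of $\fA$ to those of $\fB$. The same construction with
$\theta^{-1}$ gives its inverse.

Choosing $S$ and $u'$ once for each orbit, we obtain a bijection $\pi$ between
the two universes such that each $\pi(x)$ equals $\theta_{u'}(x)$ for some
extension $u'$ of $u$. By induction, $\pi$ matches the witnesses for the
quantifier at $\bar x$ with those at $\theta_u\bar x$.
\end{proof}

\subsection{Interpretations}
A $d$-dimensional \emph{interpretation} $\Phi$ in $\Cm$ consists of formulae
defining a set of $d$-tuples, an equivalence relation on it, and relations on the
equivalence classes. It takes a structure $\fA$ to the structure $\Phi\fA$ whose
elements are the classes $[\bar x]$. Automorphisms of $\fA$ act on $\Phi\fA$. Let
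$\rho\ge2$ bound the arities of $\Phi\fA$.

\begin{lem}\label{lem:step}
Suppose that $(m+2)s\le n$ and $\rho(d+1)s\le n$. If there is a twist between
$\fA$ and $\fB$, and if $\Phi\fA$ and $\Phi\fB$ are supported, then there is a
twist between $\Phi\fA$ and $\Phi\fB$.
\end{lem}

The point is that $s$ does not grow, so the Lemma can be applied any number of
times.

\begin{proof}
Let $u\in\mathcal U_T$, and let $x$ be an element of $(\Phi\fA)[T]$. Choose a
support $S\subset T$ of $x$, a representative $\bar x$, and a set $T_1\supset S$
of size at most $(d+1)s$ such that $\bar x$ lies in $\fA[T_1]$. Extend $u|_S$ to
$u_1\in\mathcal U_{T_1}$ and set
$$
\theta'_u(x):=[\theta_{u_1}\bar x].
$$
This is an element of $\Phi\fB$ by Lemma \ref{lem:count}.

Any other extension is $u_1+k|_{T_1}$ with $k\in K_S$, and gives
$[\theta_{u_1}k\bar x]$. Since $k$ fixes $x$, the tuples $k\bar x$ and $\bar x$ are
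equivalent. By Lemma \ref{lem:count} so are their images. Thus $\theta'_u(x)$ does
not depend on $u_1$. Given a second choice $(S',\bar x',T_1')$, extend
$u|_{S\cup S'}$ to $T_1\cup T_1'$ and use its restrictions for both. Lemma
\ref{lem:count} again shows that the results agree. So $\theta'_u$ is well defined
and compatible with restriction.

The identities \eqref{eq:equiv} for $\theta'$ follow from those for $\theta$. They
show that $S$ is a support of $\theta'_u(x)$, so $\theta'_u$ takes values in
$(\Phi\fB)[T]$. The same construction with $\theta^{-1}$ gives an inverse map.

Finally take at most $\rho$ elements of $(\Phi\fA)[T]$. Restrict $u$ to the union
of their supports, and extend it to the union of the corresponding sets $T_1$,
which has size at most $\rho(d+1)s$. This single extension computes $\theta'_u$ on
all the elements. By Lemma \ref{lem:count}, $\theta'_u$ therefore preserves and
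reflects the relations.
\end{proof}

\subsection{Proof of the lower bound}
We use the following theorem of Gr\"adel, Pakusa, Schalth\"ofer and Kaiser
\cite{GPSK}. Every CPT program is equivalent to one which applies an initial
interpretation to its input, iterates a second interpretation until a halting
sentence holds, and then evaluates an output sentence. The number of steps and
the sizes of the structures are subject to a polynomial bound. The formulae
belong to first-order logic with the equicardinality quantifier, so on finite
structures they can be written in $\Cm$ for some $m$.

Fix such a program. Enlarge $m$ so that, for both interpretations $\Phi$ and
every $l$, a sentence of $\Cm$ expresses that $\Phi\fA$ has $l$ elements. Run the
program on $\fA_n(0)$ and $\fA_n(1_o)$. These have $O(n^3)$ elements, so the
bound on sizes is at most $p^t$ for a positive integer $t=O(\log n)$. Put
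$s:=10^4t^4$, and take $n$ large enough for Theorem \ref{thm:supp} and Lemmas
\ref{lem:count} and \ref{lem:step} to apply.

By Lemma \ref{lem:start} there is a twist between the inputs. Suppose that there
is one at some stage of the two runs. By Lemma \ref{lem:count} the halting and
output sentences have the same values in both, and the next two structures have
the same size. So either both exceed the bound or neither does. In the latter
case $H$ acts on them with orbits of size at most $p^t$. Theorem \ref{thm:supp},
applied to the stabilisers, shows that they are supported. Lemma \ref{lem:step}
then gives a twist between them. By induction the two runs have the same outcome.

Now consider the property of being isomorphic to $\fA_n(0)$ for some $n$. It is
decidable in polynomial time, because $\fA_n(0)$ can be constructed in polynomial
time and isomorphism of structures with bounded colour classes is in polynomial
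time \cite{FHL}. By Lemma \ref{lem:noniso} it separates $\fA_n(0)$ from
$\fA_n(1_o)$ for every $n$. No CPT program does so, which proves part (ii) of the
Theorem. $\hfill\square$

\begin{remark}
We have not tried to minimise the arity $60q$ in Section \ref{sec:struct}. For the
dihedral group of order $8$ it cannot be brought down to that of graphs, by
\cite{LS}. The Theorem does not determine the largest size of colour class for
which CPT captures polynomial time on graphs.
\end{remark}

\end{document}
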